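\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\hd}{\mathcal{H}^d}
\newcommand{\ve}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\rect}{\mathrm{rect}}
\newcommand{\pu}{\mathrm{pu}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\spt}{spt}

\title{A travelling salesman theorem for Lipschitz images of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

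\begin{abstract}
We characterise the Lipschitz images of subsets of $[0,1]^d$, for every $d$ and among all metric spaces. Write $k^d$ points of a space $X$ in a $k\times\dots\times k$ array, so as to minimise the sum of the distances between neighbouring entries. We show that $X$ is such an image if and only if this sum is always $O(k^{d-1})$, and that the two best constants are comparable. The main step is a Frostman lemma for Lipschitz images: if each measure on $X$ has a big piece in a Lipschitz image, then one Lipschitz image covers all of $X$. As applications, we show that a Souslin set is either covered by countably many Lipschitz images or carries a purely unrectifiable measure, and we identify the $d$-rectifiable part of an arbitrary Radon measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The building blocks of rectifiability are the \textbf{Lipschitz images} $f([0,1]^d)$. For a set $E\subset\R^n$, let $\LL(E)$ be the least Lipschitz constant of a map $f:[0,1]^d\to\R^n$ whose image contains $E$, with $\LL(E)=\infty$ if there is no such map. The \textbf{Lipschitz image problem} asks which sets have $\LL(E)<\infty$, and how large $\LL(E)$ is.

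When $d=1$ the answer is classical. The number $\LL(E)$ is the length of the shortest curve through $E$, and it is the supremum of the lengths of the optimal travelling salesman paths through finite subsets of $E$. The \textbf{Analyst's Travelling Salesman Theorem} of Jones \cite{Jo} and Okikiolu \cite{Ok} evaluates it:
\[
\LL(E)\approx_n \diam(E)+\sum_Q\beta_E(3Q)^2\ell(Q).
\]
Here $Q$ runs over the dyadic cubes and $\beta_E$ measures the deviation of $E$ from a line. Badger and Schul \cite{BS1} went on to characterise the measures carried by rectifiable curves.

For $d\ge2$ there have been two lines of work. The first keeps the $\beta$ coefficients and \textbf{changes the covering object}. It starts with the uniformly rectifiable sets of David and Semmes \cite{DS} and continues with the theorem of Azzam and Schul \cite{AS}. Villa \cite{Vi}, together with a construction of Hyde \cite{Hy}, showed that the $d$-dimensional $\beta$ sum of a set is comparable to the area of a topologically stable surface covering it. Such a surface need not lie in a Lipschitz image. Indeed, a Cantor set in $\R^3$ with $9^j$ cubes of side $3^{-j}/j$ in generation $j$ has a finite two-dimensional $\beta$ sum, while Alberti and Cs\"ornyei showed that no Lipschitz image of the square contains it (see \cite[Section 1]{BS2}).

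The second line keeps Lipschitz images and finds \textbf{sufficient conditions}: flatness in David and Toro \cite{DT}, a square packing condition in Badger and Schul \cite{BS2}, and upper Minkowski dimension below $d$ in Balka and Keleti \cite{BK}. None of these is necessary. The lack of a metric characterisation for $d\geq 2$ is pointed out in \cite{BS2}, and the corresponding problem for measures is recorded as open in \cite{Ba1,Ba2}.

In this paper we give a necessary and sufficient condition. A salesman's path is an arrangement of points in a row. We replace the row by a \textbf{$d$-dimensional array}. The following is a short form of Theorem \ref{t:main}.

\begin{theorem}\label{t:intro}
Let $d\ge1$. A metric space $X$ is a Lipschitz image of a subset of $[0,1]^d$ if and only if there is $M<\infty$ such that, for every $k$, any $k^d$ points of $X$ (repetitions allowed) can be written in a $k\times\dots\times k$ array with
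\[
\sum_{\textup{neighbouring entries }x,\,y}|x-y|\le Mk^{d-1}.
\]
The best $M$ and the best Lipschitz constant are comparable, with constants depending only on $d$.
\end{theorem}

The hypothesis controls only the \emph{average} distance between neighbours, and the arrays for different lists are unrelated. A good array is Lipschitz on most of its entries, so the hypothesis covers a large part of each list. Covering the remainder by iteration loses a factor which grows with the number of points. The next result (see Corollary \ref{c:big}) removes this loss, and it is the heart of the paper.

\begin{theorem}\label{t:intro2}
Let $E\subset\R^n$ be compact. Suppose that every probability measure on $E$ gives mass at least $\theta>0$ to the image of some $L$-Lipschitz map $[0,1]^d\to\R^n$. Then $E$ is contained in the image of a single such map with Lipschitz constant at most $C(d)\,\theta^{-1/d}(L+\diam E)$.
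\end{theorem}

\subsection{Relevance and further applications}
Our criterion is metric and finitary, like the description of curves by salesman paths. It is not a sum of single-scale coefficients like that of Jones, and we do not claim that it can be evaluated efficiently in general. It does have concrete consequences, stated in full in Section \ref{s:appl}.
\begin{itemize}
\item A Borel set is covered by countably many Lipschitz images, with nothing left over, if and only if every finite measure on it is $d$-rectifiable. Thus the problem for sets and the problem for measures are tied together (Theorem \ref{t:count}).
\item The mass of the $d$-rectifiable part of a probability measure is the largest proportion of a random sample that can be placed in a short array. This gives a pointwise identification of the rectifiable part of any Radon measure (Theorem \ref{t:random} and Corollary \ref{c:point}).
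\item The part of an algebraic hypersurface of degree $D$ in the unit cube is covered by $O(D)$ images of $1$-Lipschitz maps on $[0,1]^d$. This order is optimal (Theorem \ref{t:alg}).
\end{itemize}

\subsection{Sketch of the proof}
Necessity of the array condition comes from convexity. We lift the points to the cube and assign them to the array by optimal transport. The assignment is the gradient of a convex function, so its total variation is bounded.

For sufficiency, we first prove a gluing theorem: Lipschitz images of any number and size can be attached to a given one, and the quantities $\LL^d$ add, up to one constant. Optimal transport makes room in the domain for a fixed proportion of the attachments, while enlarging the cube by a factor very close to $1$. We repeat this until all are placed.

Next we take an \emph{optimal} parametrisation of a finite set, and give each point the volume of its Voronoi cell in the domain. A subset of small measure can be glued back onto its complement cheaply. By optimality, every subset of nearly full measure must then be almost as hard to cover as the whole set. We test the array condition on this measure.

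\subsection{Structure of the paper}
Section \ref{s:prel} fixes notation. Sections \ref{s:thms} and \ref{s:appl} contain the statements. Sections \ref{s:rem} and \ref{s:lit} discuss the array condition and earlier work. The proof of the main theorem occupies Sections \ref{s:red} to \ref{s:end}, and the applications are proved in Sections \ref{s:meas} and \ref{s:alg}. A standard maximal function estimate is proved in the Appendix.

\section{Preliminaries}\label{s:prel}

The integer $d\ge1$ is fixed. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $d$, and $a\approx b$ if $a\lesssim b\lesssim a$. Distance in any metric space is written $|x-y|$, and $\R^d$ carries the Euclidean metric. Balls $B(x,r)$ are open. Lebesgue measure is $|A|$, cardinality is $\#A$, and $[k]=\{1,\dots,k\}$.

\subsection{Lipschitz size}
For a metric space $X$, set
\[
\LL(X):=\inf\{s\ge0: X \text{ is the image of a subset of }[0,s]^d\text{ under a $1$-Lipschitz map}\}.
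\]
For subsets of $\R^n$ this agrees with the definition above, by Kirszbraun's theorem. We also need maps defined on the whole cube. If $Y$ is a compact geodesic space and $S\subset Y$, set
\[
\LL_Y(S):=\inf\{s\ge0: S\subset f([0,s]^d)\text{ for some $1$-Lipschitz } f:[0,s]^d\to Y\}.
\]
We extend such maps to $\R^d$ by composing with the nearest point projection onto the cube.

\subsection{Rectifiable measures}
Let $\mu$ be a finite Borel measure on a complete separable metric space, or a Radon measure on $\R^n$. It is \emph{$d$-rectifiable} if it is carried by countably many closed sets $S$ with $\LL(S)<\infty$. It is \emph{purely $d$-unrectifiable} if it vanishes on all such sets. We do not assume $\mu\ll\hd$. There is a unique decomposition $\mu=\mu_\rect+\mu_\pu$ into measures of these two kinds, and $\mu_\rect$ is the restriction of $\mu$ to a Borel set \cite[Section 1]{Ba1}. Finite unions of sets with $\LL<\infty$ have $\LL<\infty$, so
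\begin{equation}\label{e:rectmass}
\mu_\rect(X)=\sup\{\mu(S):S\text{ closed},\ \LL(S)<\infty\}.
\end{equation}

\subsection{Convex functions}
We use three classical facts. As usual, $\partial\vp$ is the subdifferential.
\begin{enumerate}
\item[(C1)] (Rockafellar \cite[Theorem 24.8]{Ro}.) Suppose $a_i,z_i\in\R^d$, $1\le i\le N$, satisfy $\sum a_i\cdot z_i\ge\sum a_i\cdot z_{\pi(i)}$ for every permutation $\pi$. Then there is a convex function $\vp$ with $z_i\in\partial\vp(a_i)$ for all $i$.
\item[(C2)] (Brenier \cite{Br}.) If $K\subset\R^d$ is a cube and $m$ is a finitely supported measure of total mass $|K|$, there is a convex $\vp:\R^d\to\R$ whose gradient pushes Lebesgue measure on $K$ forward to $m$.
\item[(C3)] (Moreau; see \cite[Section 31]{Ro}.) If $\psi:\R^d\to\R$ is convex, each $w\in\R^d$ is uniquely of the form $p(w)+q(w)$ with $q(w)\in\partial\psi(p(w))$. The maps $p$ and $q$ are $1$-Lipschitz.
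\end{enumerate}

\subsection{Constants}
The following depend only on $d$, and are chosen in this order.
\begin{enumerate}
\item $C_1$: the gluing constant, in Theorem \ref{t:glue}.
\item $\ve_0$ and $c_0$: the constants of Lemma \ref{l:voronoi}.
\item $\kappa$: the threshold for cheap sets, in Section \ref{s:frost}.
\item $C_2$: the Frostman constant, in Theorem \ref{t:frost}.
\end{enumerate}

\section{The theorems in precise form}\label{s:thms}

\subsection{Arrays}
Two points $a,b\in[k]^d$ are \emph{neighbours}, written $a\sim b$, if $|a-b|=1$.

\begin{definition}
An \emph{array} in $X$ is a map $u:[k]^d\to X$. Its \emph{length} is
\[
\len(u):=k^{1-d}\sum_{a\sim b}|u(a)-u(b)|,
\]
where each unordered pair is counted once. For a list $x_1,\dots,x_N\in X$ with $N\ge k^d$, put
\[
\TT_k(x_1,\dots,x_N):=\min\{\len(a\mapsto x_{\iota(a)}):\ \iota:[k]^d\to[N]\text{ injective}\}.
\]
Finally, put
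\[
\TT(X):=\sup_{k\geq 1}\ \sup_{x_1,\dots,x_{k^d}\in X}\TT_k(x_1,\dots,x_{k^d}).
\]
\end{definition}

\subsection{Statement of the main result}

\begin{theorem}\label{t:main}
For every nonempty metric space $X$ we have $\LL(X)\approx\TT(X)$.
\end{theorem}

In particular, the constants for subsets of $\R^n$ do not depend on $n$.

\subsection{A Frostman lemma}
Frostman's lemma says that a set of large Hausdorff content carries a measure which is small on all small balls. Here is the analogue for $\LL$.

\begin{theorem}\label{t:frost}
Let $X$ be a bounded metric space and let $0<t<\LL(X)$. There is a finitely supported probability measure $\mu$ on $X$ such that
\begin{equation}\label{e:frost}
\mu(S)\le C_2\Big(\frac{\LL(S)+\diam X}{t}\Big)^d\qquad\text{for all }S\subset X.
\end{equation}
If $X$ is a subset of a compact geodesic space $Y$, the same holds with $\LL_Y$ in place of $\LL$.
\end{theorem}

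\begin{corollary}\label{c:big}
Let $X$ be a bounded metric space, $\theta>0$ and $L\ge0$.
\begin{enumerate}
\item If every finitely supported probability measure on $X$ gives mass at least $\theta$ to some set $S$ with $\LL(S)\le L$, then $\LL(X)\lesssim\theta^{-1/d}(L+\diam X)$.
\item If $X$ is compact and geodesic, and these sets can be taken to be images of $L$-Lipschitz maps $[0,1]^d\to X$, then there is a surjection $[0,1]^d\to X$ with Lipschitz constant $\lesssim\theta^{-1/d}(L+\diam X)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply the hypothesis to the measure in \eqref{e:frost}, and let $t$ increase to $\LL(X)$, or to $\LL_X(X)$ in the second case.
\end{proof}

The power of $\theta$ is sharp. For $N\geq2$ points at mutual distance $1$ we may take $L=0$ and $\theta=1/N$, while $\LL\approx N^{1/d}$.

\subsection{Gluing}
Both theorems rest on the following one.

\begin{theorem}\label{t:glue}
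Let $S_0,S_1,S_2,\dots$ be finitely or countably many nonempty subsets of a metric space. Then
\[
\LL\Big(\bigcup_{j\ge0}S_j\Big)^d\le C_1\Big(\LL(S_0)^d+\sum_{j\ge1}\big(\LL(S_j)+\dist(S_j,S_0)\big)^d\Big).
\]
In a compact geodesic space $Y$, the same holds with $\LL_Y$ in place of $\LL$.
\end{theorem}

\section{Applications}\label{s:appl}

\subsection{Countable covers}
Recall that a Souslin set is a continuous image of a Polish space. Borel subsets of complete separable metric spaces are Souslin.

\begin{theorem}\label{t:count}
Let $A$ be a Souslin subset of a complete separable metric space. Exactly one of the following holds.
\begin{enumerate}
\item $A$ is a countable union of Lipschitz images of subsets of $[0,1]^d$.
\item Some compact subset of $A$ carries a purely $d$-unrectifiable probability measure.
\end{enumerate}
\end{theorem}

\subsection{Rectifiable measures}
Theorem \ref{t:main} tests all lists. For a single measure, it is enough to test a random one.

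\begin{theorem}\label{t:random}
Let $\mu$ be a Borel probability measure on a complete separable metric space $X$, and let $\xi_1,\xi_2,\dots$ be independent points with law $\mu$. Fix $0<\theta<1$ and put $N_k=\lceil k^d/\theta\rceil$. Almost surely,
\begin{align*}
\sup_k\TT_k(\xi_1,\dots,\xi_{N_k})&<\infty &&\text{if }\theta<\mu_\rect(X),\\
\lim_{k\to\infty}\TT_k(\xi_1,\dots,\xi_{N_k})&=\infty &&\text{if }\theta>\mu_\rect(X).
\end{align*}
\end{theorem}

For a Radon measure $\mu$ on $\R^n$, $x\in\spt\mu$ and $r>0$, draw the $\xi_i$ independently from the normalised restriction of $\mu$ to $B(x,r)$, and set
\[
\tau_\mu(x,r):=\liminf_{k\to\infty}\mathbb{E}\,\TT_k(\xi_1,\dots,\xi_{2k^d}).
\]

\begin{corollary}\label{c:point}
For every Radon measure $\mu$ on $\R^n$ and every $d\ge1$,
\begin{align*}
\mu_\rect&=\mu|_{\{x:\ \tau_\mu(x,r)<\infty\text{ for all small }r\}},\\
\mu_\pu&=\mu|_{\{x:\ \tau_\mu(x,r)=\infty\text{ for all small }r\}}.
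\end{align*}
\end{corollary}

This is an answer to the identification problem of \cite{Ba1} for $d$-rectifiable measures. It uses only distances between sample points. Unlike a $\beta$ coefficient, however, $\tau_\mu(x,r)$ sees all the scales below $r$.

\subsection{Algebraic hypersurfaces}

\begin{theorem}\label{t:alg}
Let $d\ge2$, and let $P$ be a real polynomial of degree $D\ge1$ on $\R^{d+1}$. Then
\[
\LL\big(\{P=0\}\cap[0,1]^{d+1}\big)\lesssim D^{1/d}.
\]
\end{theorem}

A union of $D$ parallel hyperplanes shows that this is sharp. The theorem contains the classical $O(D)$ bounds for the area and the covering numbers of the hypersurface. The Yomdin--Gromov lemma gives smooth charts with values \emph{in} the hypersurface, and their number is polynomial in $D$ \cite{BN}. Our charts leave the hypersurface. They must, since it may have about $D^{d+1}$ components.

\section{Some remarks on the array condition}\label{s:rem}

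\subsection{Why a sum of distances?}
One might expect to ask that all neighbours be $O(1/k)$ apart, or that this hold in an $\ell^p$ average. For $p>1$ this fails already when $X=\{x,y\}$. If half of the list is $x$ and half is $y$, every arrangement has $\gtrsim k^{d-1}$ unequal pairs of neighbours. The $\ell^p$ average is then $\gtrsim k^{-1/p}|x-y|$. So $p=1$ is the only exponent $p\geq 1$ for which Theorem \ref{t:intro} can hold.

\subsection{A case in which it can be computed}
Let $T$ be the vertex set of a finite tree with root $o$, positive edge lengths and the path metric. Put $v(x)=0$ at the leaves, and at the other vertices put
\[
v(x):=\Big(\sum_{y\text{ child of }x}\big(|x-y|+v(y)\big)^d\Big)^{1/d}.
\]

\begin{proposition}\label{p:tree}
If $d\ge2$, then $\LL(T)\approx v(o)$.
\end{proposition}

For example, let $d=2$, let each vertex other than a leaf have nine children, and let the edges of generation $j$ have length $3^{-j}a_j$. Then $v(o)=\sum a_j$, while the sum of the squared edge lengths is $\sum a_j^2$. This is the gap behind the example of Alberti and Cs\"ornyei. The proposition is proved in Section \ref{s:alg}.

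\section{Remarks on the literature}\label{s:lit}

\subsection{Closest results}
Balka and Keleti \cite{BK} use orderings of finite subsets to characterise H\"older images of subsets of the line. The upper bound in Proposition \ref{p:tree} refines the square packing construction of \cite{BS2}. For $d=1$, Theorem \ref{t:frost} is close to Bird's cost allocation for minimal spanning trees \cite{Bi}; for Hausdorff measures, see Howroyd \cite{Ho}. Theorem \ref{t:random} is in the tradition of Beardwood, Halton and Hammersley \cite{BHH}. For $\mu\ll\hd$, rectifiability is characterised by Preiss's density theorem \cite{Pr}.

\subsection{Sources of the tools}
G\'asp\'ar \cite{Ga} recently used the maps $p$ of (C3) to solve Laczkovich's problem on Lipschitz maps onto cubes, and Lemma \ref{l:room} belongs to the same circle of ideas. Lemma \ref{l:sort} is a discrete form of the fact that bounded monotone maps have locally bounded variation \cite{AA}. Making a map constant on a ball in order to insert another map is a familiar device for Sobolev mappings \cite{BrL,HT}. Lemma \ref{l:max} is the usual Lipschitz truncation \cite{AF,Ha}. The first step in the proof of Theorem \ref{t:count} is standard in descriptive set theory; compare \cite{So}.

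\section{First reductions}\label{s:red}

We begin by reducing to finite sets in a compact geodesic space.

\begin{lemma}\label{l:red}\
\begin{enumerate}
\item $\LL(X)=\sup\{\LL(F):F\subset X\text{ finite}\}$.
\item If each point of $S$ is the limit of a sequence $x_j\in S_j$, then $\LL(S)\le\liminf_j\LL(S_j)$. In particular $\LL(\overline S)=\LL(S)$.
\item Let $Y$ be compact and geodesic. Then $\LL_Y$ is finite on finite sets, the infimum defining it is attained when finite, and $\LL_Y(S)=\sup\{\LL_Y(F):F\subset S\text{ finite}\}$.
\item Every finite metric space $F$ embeds isometrically in a compact geodesic space $Y$ such that $\LL_Y(S)=\LL(S)$ for all $S\subset F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $g$ \emph{expanding} if $|g(x)-g(y)|\ge|x-y|$ for all $x,y$. Then $\LL(X)$ is the infimum of the $s$ for which there is an expanding map $X\to[0,s]^d$.

For (1), let $s$ exceed the supremum. The maps $X\to[0,s]^d$ which are expanding on a given finite set form a nonempty closed subset of the compact product $([0,s]^d)^X$. These subsets have the finite intersection property, so some map lies in all of them.

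For (2), we may assume by (1) that $S$ is finite. Let $s>\liminf\LL(S_j)$. Along a subsequence there are expanding maps $g_j:S_j\to[0,s]^d$, and $g_j(x_j)$ converges for each of the finitely many sequences $x_j\to x\in S$. The limits define an expanding map on $S$.

In (3), a finite set lies on a rectifiable curve. The other two claims follow from the Arzel\`a--Ascoli theorem, the last one by taking finite sets which increase to a dense subset of $S$.

For (4), take $Y=[0,\diam F]^F$ with the supremum norm and the embedding $x\mapsto(|x-y|)_{y\in F}$. A $1$-Lipschitz map into $Y$ extends to the whole cube, one coordinate at a time, by McShane's formula and truncation.
\end{proof}

It therefore suffices to prove Theorem \ref{t:glue} for $\LL_Y$ and for finitely many finite sets. Indeed, a finite subset of $\bigcup S_j$ is covered by finite subsets of finitely many $S_j$. These can be enlarged so that they almost realise the distances $\dist(S_j,S_0)$.

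\section{Making room in the domain}

The next lemma opens up a prescribed volume at each of finitely many points. Its cost depends only on the total volume. It is essential that the Lipschitz constant is exactly $1$, since we shall iterate.

\begin{lemma}\label{l:room}
Let $m$ be a finitely supported measure on $\R^d$ with total mass $h^d>0$. There is a $1$-Lipschitz surjection $p:\R^d\to\R^d$ such that
\begin{equation}\label{e:room}
w-p(w)\in[0,h]^d\quad\text{for all }w,\qquad |p^{-1}(A)|\ge m(A)\quad\text{for all finite sets }A.
\end{equation}
\end{lemma}

\begin{proof}
Let $K=[0,h]^d$, take $\vp$ from (C2), and put
\[
\psi(x)=\max_{z\in K}\,(x\cdot z-\vp(z)).
\]
This is a finite convex function, and each $\partial\psi(x)$ is a nonempty subset of $K$. Let $p,q$ be given by (C3). Then $w-p(w)=q(w)\in K$. If $z\in\partial\psi(x)$, uniqueness in (C3) gives $p(x+z)=x$ and $q(x+z)=z$. In particular $p$ is onto.

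If $z\in K$ and $\nabla\vp(z)=x$, then $z$ attains the maximum defining $\psi(x)$, so $z\in\partial\psi(x)$. Hence
\[
q(p^{-1}(A))\supset\{z\in K:\nabla\vp(z)\in A\}.
\]
The set on the right has measure $m(A)$, and the $1$-Lipschitz map $q$ does not increase Lebesgue measure.
\end{proof}

\section{Proof of the gluing theorem}

\subsection*{Where things stand}
We have a compact geodesic space $Y$ and finite sets $S_0,\dots,S_N\subset Y$. We first parametrise each $S_j$, $j\ge1$, by a map which is constant on the boundary of a ball. We then use Lemma \ref{l:room} to insert these balls into a parametrisation of $S_0$.

\subsection{The maps to be inserted}
For $j\ge1$, choose $y_j\in S_0$ and $y_j'\in S_j$ with $|y_j-y_j'|=\dist(S_j,S_0)$, and put
\[
\rho_j=\sqrt d\,\LL_Y(S_j),\qquad t_j=2\rho_j+|y_j-y_j'|.
\]
If $t_j=0$ then $S_j\subset S_0$, and we discard $j$. After a translation of the domain, there is a $1$-Lipschitz $f_j:\R^d\to Y$ with $f_j(0)=y_j'$ and $S_j\subset f_j(\overline B(0,\rho_j))$. Let $\gamma_j$ be a unit speed geodesic from $y_j'$ to $y_j$, and define
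\[
g_j(z)=\begin{cases}
f_j(z),&|z|\le\rho_j,\\
f_j\big((2\rho_j-|z|)\,z/|z|\big),&\rho_j<|z|\le2\rho_j,\\
\gamma_j(|z|-2\rho_j),&2\rho_j<|z|\le t_j.
\end{cases}
\]
The map $g_j:\overline B(0,t_j)\to Y$ is $1$-Lipschitz, its image contains $S_j$, and it equals $y_j$ on the boundary sphere.

For a set $J$ of indices, write $V(J)=\sum_{j\in J}t_j^d$. Let $J_0$ be the set of all indices $j\ge1$ that were not discarded. After rescaling the metric, it is enough to show that
\begin{equation}\label{e:goal}
\LL_Y(S_0)\le1\ \text{ and }\ V(J_0)\le1\quad\Longrightarrow\quad\LL_Y\Big(\bigcup_jS_j\Big)\lesssim1.
\end{equation}

\subsection{One round of insertions}
For $J\subset J_0$, let $S(J)$ be the union of $S_0$ and the sets $S_j$ with $j\in J_0\setminus J$. So $J$ lists the sets still to be inserted. Put $\lambda=4^d/(4^d+1)<1$.

\begin{lemma}\label{l:round}
Let $\emptyset\ne J\subset J_0$ and $\ell\ge1$, and suppose $\LL_Y(S(J))\le\ell$. Put $\ve=\frac12V(J)^{1/(2d)}$. Then there is $J'\subset J$ with
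\[
V(J')\le\lambda V(J)\qquad\text{and}\qquad\LL_Y(S(J'))\le e^{14\ve}\ell.
\]
\end{lemma}

\begin{proof}
Note that $\ve\le\frac12$. Let $f:\R^d\to Y$ be $1$-Lipschitz with $S(J)\subset f([0,\ell]^d)$. For $j\in J$, choose $x_j\in[0,\ell]^d$ with $f(x_j)=y_j$, and put $R_j=t_j/\ve$. Apply Lemma \ref{l:room} to
\[
m=\sum_{j\in J}R_j^d\,\delta_{x_j},\qquad\text{for which}\qquad h=V(J)^{1/d}/\ve=4\ve .
\]
We obtain a map $p$. By \eqref{e:room}, $p^{-1}([0,\ell]^d)\subset[0,\ell+h]^d$. Also $R_j\le h$ for all $j\in J$.

\emph{Step 1: choosing the balls.} Go through $J$ in order of decreasing $R_j$. Accept $j$ if there is a point $z_j\in p^{-1}(x_j)$ such that $B_j:=\overline B(z_j,R_j)$ is disjoint from the balls accepted earlier, and fix one such point. Otherwise reject $j$. Let $J'$ be the set of rejected indices.

If $j\in J'$ and $z\in p^{-1}(x_j)$, then $\overline B(z,R_j)$ meets an accepted ball $B_i$ with $R_i\ge R_j$. Hence $z\in\overline B(z_i,2R_i)$. By \eqref{e:room},
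\[
\sum_{j\in J'}R_j^d\le\big|p^{-1}(\{x_j:j\in J'\})\big|\le\sum_{i\in J\setminus J'}|\overline B(z_i,2R_i)|\le4^d\sum_{i\in J\setminus J'}R_i^d.
\]
This says that $V(J')\le4^d(V(J)-V(J'))$, that is, $V(J')\le\lambda V(J)$.

\emph{Step 2: inserting the maps.} Let $\pi:\R^d\to\R^d$ be the identity outside the accepted balls. On an accepted ball $B_j$, set
\[
\pi(z_j+r\omega)=z_j+\frac{(r-t_j)_+}{1-\ve}\,\omega,\qquad0\le r\le R_j,\quad|\omega|=1.
\]
Since $t_j=\ve R_j$, the map $\pi$ is continuous and $(1-\ve)^{-1}$-Lipschitz. It collapses $\overline B(z_j,t_j)$ to $z_j$, and maps $B_j\setminus B(z_j,t_j)$ onto $B_j$. Thus $f\circ p\circ\pi$ is equal to $y_j$ on $\overline B(z_j,t_j)$. Define
\[
\widetilde f(z)=\begin{cases}g_j(z-z_j)&\text{if }z\in B(z_j,t_j)\text{ for some }j\in J\setminus J',\\ f(p(\pi(z)))&\text{otherwise.}\end{cases}
\]
The two formulas agree on the boundary spheres. By splitting segments at these spheres, we see that $\widetilde f$ is $(1-\ve)^{-1}$-Lipschitz on $\R^d$.

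\emph{Step 3: the image.} The cube $K=[-h,\ell+2h]^d$ contains $[0,\ell+h]^d$ and all the accepted balls. So $\widetilde f(K)\supset S_j$ for each accepted $j$. Now let $x\in[0,\ell]^d$. As $p$ is onto, $x=p(w)$ for some $w\in[0,\ell+h]^d$. Moreover $w=\pi(z)$ for some $z\in K$ lying outside all the balls $B(z_j,t_j)$. Then $\widetilde f(z)=f(x)$. Hence $\widetilde f(K)\supset S(J')$, and
\[
\LL_Y(S(J'))\le\frac{\ell+12\ve}{1-\ve}\le(1+12\ve)(1+2\ve)\,\ell\le e^{14\ve}\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:glue}]
Start with $J=J_0$ and $\ell=1$, and apply Lemma \ref{l:round} repeatedly. Each round removes at least one index, so the process ends with $J=\emptyset$. After $i$ rounds we have $V(J)\le\lambda^i$. Therefore
\[
\LL_Y\Big(\bigcup_jS_j\Big)\le\exp\Big(7\sum_{i\ge0}\lambda^{i/(2d)}\Big),
\]
which proves \eqref{e:goal}.
\end{proof}

\section{Construction of the Frostman measure}\label{s:frost}

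\subsection*{Where things stand}
Theorem \ref{t:glue} is now available. To prove Theorem \ref{t:frost}, Lemma \ref{l:red} lets us pass to a finite subset $F$ of a compact geodesic space $Y$ with $s:=\LL_Y(F)>t$. Fix a $1$-Lipschitz map $f:[0,s]^d\to Y$ whose image contains $F$.

\subsection{The Voronoi measure}
Choose $Z\subset[0,s]^d$ containing exactly one preimage of each point of $F$. Partition $[0,s]^d$ into Borel cells $U_z$, $z\in Z$, by assigning each point to a nearest point of $Z$. Define a probability measure $\sigma$ on $F$ by
\[
\sigma(\{f(z)\})=s^{-d}|U_z|.
\]

\begin{lemma}\label{l:voronoi}
There are $\ve_0,c_0\in(0,1)$, depending only on $d$, such that every $S\subset F$ with $\sigma(S)\ge1-\ve_0$ satisfies $\LL_Y(S)\ge c_0s$.
\end{lemma}

\begin{proof}
Let $Z_S=Z\cap f^{-1}(S)$, which is nonempty. For $z\in Z\setminus Z_S$, put $r_z=\dist(z,Z_S)$, so that $0<r_z\le\sqrt d\,s$. Every point of $B(z,r_z/2)$ is strictly closer to $z$ than to $Z_S$. Hence this ball misses the cells of the points of $Z_S$. Its intersection with $[0,s]^d$ has measure at least $(r_z/(2\sqrt d))^d$.

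By Vitali's lemma, there are disjoint balls $B(z_j,r_j/2)$ in this finite family such that the balls $B(z_j,3r_j/2)$ cover $Z\setminus Z_S$. Then
\[
\sum_jr_j^d\le(2\sqrt d)^d\,\sigma(F\setminus S)\,s^d\le(2\sqrt d)^d\ve_0s^d.
\]
Put $S_j=f(Z\cap B(z_j,3r_j/2))$. Restricting $f$ to a cube of side $3r_j$ shows that $\LL_Y(S_j)\le3r_j$. The ball $B(z_j,3r_j/2)$ contains a point of $Z_S$, so $S_j$ meets $S$. Since $F=S\cup\bigcup_jS_j$, Theorem \ref{t:glue} gives
\[
s^d=\LL_Y(F)^d\le C_1\LL_Y(S)^d+C_1(6\sqrt d)^d\ve_0s^d.
\]
Choose $\ve_0$ so that the last term is at most $s^d/2$, and absorb it.
\end{proof}

\subsection{Removing the cheap sets}

\begin{proof}[Proof of Theorem \ref{t:frost}]
Put $\kappa=c_0^d/(2C_1)$. Call a nonempty set $S\subset F$ \emph{cheap} if
\[
(\LL_Y(S)+\diam F)^d<\kappa s^d\sigma(S).
\]
Take a maximal disjoint family of cheap sets, and let $U$ be its union. Apply Theorem \ref{t:glue} to this family, with $S_0$ a single point of $F$. We get $\LL_Y(U)^d\le C_1\kappa s^d<(c_0s)^d$. By Lemma \ref{l:voronoi}, $\sigma(F\setminus U)>\ve_0$.

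Let $\mu$ be the normalised restriction of $\sigma$ to $F\setminus U$. By maximality, no subset of $F\setminus U$ is cheap. Hence, for every $S\subset F$,
\[
\mu(S)\le\frac{\sigma(S\setminus U)}{\ve_0}\le\frac{(\LL_Y(S)+\diam F)^d}{\ve_0\kappa s^d}.
\]
For a general $S\subset X$, apply this to $S\cap F$. We obtain \eqref{e:frost} with $C_2=1/(\ve_0\kappa)$.
\end{proof}

\section{Arrays and Lipschitz maps}

We need two lemmas which pass between arrays and Lipschitz maps. The first is a $d$-dimensional version of sorting.

\begin{lemma}\label{l:sort}
Any $k^d$ points of $[0,s]^d$ can be arranged in an array of length at most $4d^{5/2}s$. Consequently $\TT(X)\le4d^{5/2}\LL(X)$ for every metric space $X$.
\end{lemma}

\begin{proof}
Choose the arrangement $a\mapsto z(a)$ which maximises $\sum_{a\in[k]^d}a\cdot z(a)$. By (C1), there is a convex $\vp$ with $z(a)\in\partial\vp(a)$ for all $a$. Replace $\vp$ by
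\[
x\mapsto\max_a\big(\vp(a)+z(a)\cdot(x-a)\big).
\]
This preserves the inclusions, and now $\vp$ is finite, with all partial derivatives in $[0,s]$. Put
\[
\delta_j(a)=\vp(a+2e_j)-2\vp(a)+\vp(a-2e_j)\ge0.
\]

Let $a\sim b$, and set $\psi(x)=\vp(x)-\vp(a)-z(a)\cdot(x-a)$. Then $\psi$ is convex and nonnegative, and $z(b)-z(a)\in\partial\psi(b)$. If $e=\pm e_i$, the point $b+e$ lies in the convex hull of the points $a\pm2e_j$, $1\le j\le d$. Therefore
\[
(z(b)-z(a))\cdot e\le\psi(b+e)-\psi(b)\le\max_{j,\pm}\psi(a\pm2e_j)\le\sum_j\delta_j(a).
\]
So $|z(b)-z(a)|\le\sqrt d\sum_j\delta_j(a)$.

The differences $\vp(a+2e_j)-\vp(a)$ lie in $[0,2s]$. Hence the sum of $\delta_j$ along a row of $[k]^d$ in direction $e_j$ telescopes to at most $4s$. Thus $\sum_a\sum_j\delta_j(a)\le4dsk^{d-1}$. Each pair of neighbours has the form $\{a,a+e_i\}$, so each $a$ is used at most $d$ times. This proves the first claim.

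For the second, lift a list in $X$ to the domain of a $1$-Lipschitz surjection, and arrange it there.
\end{proof}

The second lemma is proved in the Appendix.

\begin{lemma}\label{l:max}
Let $u:[k]^d\to X$ be an array and let $0<\ve<1$. There is $G\subset[k]^d$ with $\#G\ge(1-\ve)k^d$ and $\LL(u(G))\lesssim\len(u)/\ve$.
\end{lemma}

\section{End of the proof of Theorem \ref{t:main}}\label{s:end}

Lemma \ref{l:sort} gives $\TT(X)\lesssim\LL(X)$. For the converse, we claim that every finite metric space $F$ satisfies
\begin{equation}\label{e:liminf}
\LL(F)\lesssim\diam F+M,\qquad\text{where }M:=\liminf_{k\to\infty}\ \max_{x_1,\dots,x_{k^d}\in F}\TT_k(x_1,\dots,x_{k^d}).
\end{equation}
We may assume $\LL(F)>0$. Let $\mu$ be the measure of Theorem \ref{t:frost} for $t=\LL(F)/2$. Choose lists of $k^d$ points of $F$ whose empirical measures converge to $\mu$ as $k\to\infty$. Since $F$ is finite, the convergence is in total variation. Along a subsequence, the lists can be arranged in arrays $u_k$ with $\len(u_k)\le M+o(1)$.

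Lemma \ref{l:max}, with $\ve=\frac12$, gives sets $S_k=u_k(G_k)\subset F$ with
\[
\mu(S_k)\ge\tfrac12-o(1)\qquad\text{and}\qquad\LL(S_k)\lesssim M+o(1).
\]
Inserting $S_k$ in \eqref{e:frost} proves \eqref{e:liminf}.

Now let $F$ be a finite subset of $X$. Clearly $M\le\TT(X)$. An array with $k=2$ which contains two given points $x,y$ has length at least $2^{1-d}|x-y|$, so $\diam F\le2^{d-1}\TT(X)$. Thus $\LL(F)\lesssim\TT(X)$, and Lemma \ref{l:red}(1) finishes the proof. \qed

\section{The applications to measures}\label{s:meas}

Throughout this section $X$ is complete and separable.

\begin{lemma}\label{l:usc}
Let probability measures $\mu_j$ on $X$ converge weakly to $\mu$. Suppose that $S_j$ are closed sets with $\LL(S_j)\le L$ and $\liminf\mu_j(S_j)\ge\theta>0$. Then there is a closed set $S$ with $\LL(S)\le L$ and $\mu(S)\ge\theta$.
\end{lemma}

\begin{proof}
By Prokhorov's theorem, a subsequence of the restrictions $\mu_j|_{S_j}$ converges weakly to a measure $\nu\le\mu$ of mass at least $\theta$. Let $S=\spt\nu$. An open ball centred on $S$ meets $S_j$ for all large $j$ in the subsequence. Hence $\LL(S)\le L$ by Lemma \ref{l:red}(2).
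\end{proof}

\begin{proof}[Proof of Theorem \ref{t:count}]
Call a set \emph{coverable} if it is a countable union of sets with $\LL<\infty$. The two alternatives exclude each other, because $\LL(\overline S)=\LL(S)$. Suppose that $A$ is not coverable, and write $A=\pi(\Omega)$ with $\Omega$ Polish and $\pi$ continuous.

Remove from $\Omega$ all open sets whose image is coverable, and call the remaining closed set $K$. By the Lindel\"of property, $\pi(\Omega\setminus K)$ is coverable. So $K\ne\emptyset$, and
\begin{equation}\label{e:kernel}
\LL(\pi(U))=\infty\quad\text{for every nonempty relatively open }U\subset K.
\end{equation}
The space $\mathcal P(K)$ of Borel probability measures on $K$ is Polish in the weak topology. For $j\ge1$, let $\mathcal M_j$ be the set of $\sigma\in\mathcal P(K)$ such that $\pi_\#\sigma(S)\ge1/j$ for some closed $S$ with $\LL(S)\le j$. By Lemma \ref{l:usc}, $\mathcal M_j$ is closed.

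We claim that $\mathcal M_j$ has empty interior. Let $z\in K$, and let $U$ be a small ball of $K$ around $z$, so that $\pi(U)$ is bounded. By \eqref{e:kernel}, we may apply Theorem \ref{t:frost} to $\pi(U)$ with $t$ as large as we like. We get a finitely supported probability measure on $\pi(U)$ which gives mass less than $1/j$ to every $S$ with $\LL(S)\le j$. Lifting it to $U$, we see that $\delta_z$ is a limit of measures outside $\mathcal M_j$. The complement of $\mathcal M_j$ is convex, and convex combinations of Dirac masses are dense. The claim follows.

By Baire's theorem, some $\sigma$ lies in no $\mathcal M_j$. Then $\pi_\#\sigma$ is purely $d$-unrectifiable. Restrict $\sigma$ to a compact set of positive measure, normalise, and push forward to obtain (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:random}]
Suppose $\theta<\mu_\rect(X)$. By \eqref{e:rectmass}, there is a closed $S$ with $\LL(S)<\infty$ and $\mu(S)>\theta$. By the law of large numbers, almost surely at least $k^d$ of the first $N_k$ points lie in $S$, for all large $k$. For these $k$, Lemma \ref{l:sort} gives $\TT_k\lesssim\LL(S)$.

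For the second claim, recall that the empirical measures $\mu_k$ of $\xi_1,\dots,\xi_{N_k}$ converge weakly to $\mu$ almost surely. Fix such an outcome, and suppose that $\TT_k\le M<\infty$ along a subsequence. For $0<\ve<1$, Lemma \ref{l:max} gives finite sets $S_k$ with $\LL(S_k)\lesssim M/\ve$ and $\mu_k(S_k)\ge(1-\ve)k^d/N_k$. By Lemma \ref{l:usc} and \eqref{e:rectmass}, $\mu_\rect(X)\ge(1-\ve)\theta$. As $\ve$ is arbitrary, $\mu_\rect(X)\ge\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:point}]
Put $\theta(x,r)=\mu_\rect(B(x,r))/\mu(B(x,r))$. By the Lebesgue--Besicovitch theorem, as $r\to0$ this ratio tends to $1$ for $\mu_\rect$-a.e.\ $x$, and to $0$ for $\mu_\pu$-a.e.\ $x$.

If $\theta(x,r)<\frac12$, then $\tau_\mu(x,r)=\infty$ by Theorem \ref{t:random} and Fatou's lemma. If $\theta(x,r)>\frac12$, choose a closed $S$ with $\LL(S)<\infty$ which carries more than half of the mass of $B(x,r)$. Outside an event whose probability is exponentially small in $k^d$, at least $k^d$ of the $2k^d$ points lie in $S$, and then $\TT_k\lesssim\LL(S)$. On that event we use the trivial bound $\TT_k\le2dkr$. Hence $\tau_\mu(x,r)<\infty$.
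\end{proof}

\section{Trees and algebraic hypersurfaces}\label{s:alg}

In this section $d\ge2$.

\begin{proof}[Proof of Proposition \ref{p:tree}]
For an edge $e$, let $\ell_e$ be its length and $T_e$ the set of vertices which it separates from $o$. H\"older's inequality and induction on the height give
\begin{equation}\label{e:v}
v(o)=\max_\mu\sum_e\ell_e\,\mu(T_e)^{1-1/d},
\end{equation}
where $\mu$ ranges over probability measures on $T$. For $A\subset[k]^d$, let $\partial A$ be the set of pairs of neighbours with exactly one member in $A$. Every array $u$ in $T$ satisfies
\begin{equation}\label{e:cuts}
\len(u)=k^{1-d}\sum_e\ell_e\,\#\partial(u^{-1}(T_e)).
\end{equation}

Let $k$ be a power of $2$, and order $[k]^d$ so that every dyadic subcube is an interval. An interval $A$ is a union of maximal dyadic subcubes, at most $2^{d+1}$ of each size. Summing a geometric series gives $\#\partial A\lesssim(\#A)^{1-1/d}$. Given a list, sort it in depth-first order and place it along our ordering of $[k]^d$. Then each $u^{-1}(T_e)$ is an interval, so $\len(u)\lesssim v(o)$ by \eqref{e:v} and \eqref{e:cuts}. Since $\diam T\le2v(o)$, \eqref{e:liminf} gives $\LL(T)\lesssim v(o)$.

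Conversely, let $\mu$ attain the maximum in \eqref{e:v}, and take lists whose empirical measures converge to $\frac12(\mu+\delta_o)$. For large $k$, each $u^{-1}(T_e)$ has at most $\frac23k^d$ elements, whatever the arrangement. Such sets $A$ satisfy the isoperimetric inequality $\#\partial A\gtrsim(\#A)^{1-1/d}$ \cite{BL}. By \eqref{e:cuts} and Lemma \ref{l:sort}, $v(o)\lesssim\TT(T)\lesssim\LL(T)$.
\end{proof}

We shall use a theorem of Wongkew \cite{Wo}. If $W\subset\R^n$ has codimension at least $2$ and is defined by polynomials of degree at most $D$, then its $\rho$-neighbourhood meets a ball of radius $R$ in volume at most $C(n)\sum_{i=2}^n(D\rho)^iR^{n-i}$.

\begin{proof}[Proof of Theorem \ref{t:alg}]
Put $n=d+1$ and $Q_0=[0,1]^n$. Let $\ve_j\downarrow0$ be regular values of $P^2$. By the intermediate value theorem, each zero of $P$ in $Q_0$ is a limit of points of $\{P^2=\ve_j\}\cap Q_0$. By Lemma \ref{l:red}(2), at the price of doubling $D$, we may assume that $\nabla P\ne0$ on $Z:=\{P=0\}$.

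\emph{Step 1: where the normal turns.} Take a sufficiently fine net $\mathcal V$ in the unit sphere, with $\#\mathcal V\lesssim1$. Then any connected set of unit vectors which misses all the hyperplanes $\omega^\perp$, $\omega\in\mathcal V$, has diameter at most $\frac1{10}$. The analytic manifold $Z$ has finitely many components. After a generic rotation of $\mathcal V$, no $\partial_\omega P$ vanishes identically on any of them. Hence
\[
W:=\bigcup_{\omega\in\mathcal V}\{P=\partial_\omega P=0\}
\]
is a union of $\#\mathcal V$ varieties of codimension at least $2$.

\emph{Step 2: the base set.} Let $\mathcal F$ consist of the closed dyadic cubes $Q\subset Q_0$ with $\dist(Q,W)\le10\ell(Q)$. Let $\mathcal W$ consist of the maximal dyadic cubes in $Q_0$ that are not in $\mathcal F$. The cubes of $\mathcal F\cup\mathcal W$ form a tree. Let $n_j$ be the number of them with side $2^{-j}$. Using Wongkew's theorem when $2^j\ge D$,
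\[
n_j\lesssim\min\big(2^{j(d+1)},\,D^22^{j(d-1)}\big).
\]
Let $S_0$ be the closure of the set of their centres. Give the edge above a cube $Q$ the length $\sqrt n\,\ell(Q)$, so that the map from the tree to the centres is $1$-Lipschitz. Apply Proposition \ref{p:tree} to finite subtrees. By \eqref{e:v}, H\"older's inequality and Lemma \ref{l:red},
\[
\LL(S_0)\lesssim\sum_{j\ge0}2^{-j}n_j^{1/d}\lesssim\sum_{j\ge0}\min\big(2^{j/d},\,D^{2/d}2^{-j/d}\big)\lesssim D^{1/d}.
\]
Every point of $Q_0$ lies in $S_0$ or in a cube of $\mathcal W$.

\emph{Step 3: the graphs.} Let $Q\in\mathcal W$ and $\ell=\ell(Q)$, and let $Q^*$ be the $3\ell$-neighbourhood of $Q$. It misses $W$. The sets $Q^*$ have bounded overlap, since $\dist(\cdot,W)\approx\ell$ on $Q^*$ unless $Q=Q_0$.

Let $x\in Z\cap Q$. On the component of $Z\cap B(x,3\ell)$ containing $x$, the unit normal varies by at most $\frac1{10}$. By path lifting, $Z$ therefore contains a graph $G_x$ of slope at most $1$ through $x$, over the open disc of radius $\ell$ about $x$ in the tangent plane. This graph contains every point at distance less than $\ell$ from $x$ in the length metric of $Z$. Also, the ball of radius $\ell/4$ about $x$ in that metric has area $\gtrsim\ell^d$.

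Choose a maximal $\ell/2$-separated subset of $Z\cap Q$ for the length metric, and let $m_Q$ be its cardinality. The corresponding graphs $G_x$ cover $Z\cap Q$, and
\[
m_Q\,\ell^d\lesssim\hd(Z\cap Q^*),\qquad\LL(G_x)+\dist(G_x,S_0)\lesssim\ell.
\]

\emph{Step 4: gluing.} By Theorem \ref{t:glue} and the bounded overlap,
\[
\LL(Z\cap Q_0)^d\lesssim D+\sum_{Q\in\mathcal W}m_Q\,\ell(Q)^d\lesssim D+\hd\big(Z\cap[-3,4]^n\big).
\]
A line not contained in $Z$ meets it at most $D$ times. By Crofton's formula, the last term is $\lesssim D$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{l:max}]
We may assume $\len(u)>0$. Put $g(a)=\sum_{b\sim a}|u(a)-u(b)|$, so that $\sum_ag(a)=2k^{d-1}\len(u)$. By a subcube of side $m$ we mean a product, contained in $[k]^d$, of $d$ intervals of $m$ integers. Put
\[
\Lambda=2\cdot3^d\len(u)/(\ve k).
\]
Let $G$ be the set of $a$ such that $g$ has average at most $\Lambda$ on every subcube containing $a$. Vitali's lemma gives
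\[
\#([k]^d\setminus G)\le3^d\Lambda^{-1}\sum_ag(a)=\ve k^d.
\]

For nonempty $I,J\subset[k]^d$, let $\rho(I,J)$ be the average of $|u(a)-u(b)|$ over $I\times J$. This quantity satisfies the triangle inequality. Let $I$ be a subcube of side $m$ which meets $G$. Join each ordered pair of points of $I$ by the lattice path which corrects the coordinates one after another. Each pair of neighbours is used by at most $m^{d+1}$ of these paths. Hence
\[
\rho(I,I)\le m^{1-d}\sum_{a\in I}g(a)\le m\Lambda.
\]

Let $a\ne b$ belong to $G$, and let $I_0$ be a subcube of side $m_0=|a-b|_\infty+1$ containing both. Choose subcubes $I_0\supset I_1\supset\dots\supset I_N=\{a\}$ with sides $m_{j+1}=\lceil m_j/2\rceil$, stopping when the side is $1$. For $j<N$ we have $m_{j+1}\le\frac23m_j$ and
\[
\rho(I_{j+1},I_j)\le2^d\rho(I_j,I_j)\le2^dm_j\Lambda.
\]
Summing gives $\rho(\{a\},I_0)\lesssim m_0\Lambda$, and the same holds for $b$. So $|u(a)-u(b)|\lesssim\Lambda|a-b|$ on $G$. Since $G\subset[0,k]^d$, we conclude that $\LL(u(G))\lesssim k\Lambda\lesssim\len(u)/\ve$.
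\end{proof}

\begin{thebibliography}{BHH}

\bibitem[AF]{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984).

\bibitem[AA]{AA} G. Alberti and L. Ambrosio, \emph{A geometrical approach to monotone functions in $\R^n$}, Math. Z. 230 (1999).

\bibitem[AS]{AS} J. Azzam and R. Schul, \emph{An analyst's traveling salesman theorem for sets of dimension larger than one}, Math. Ann. 370 (2018).

\bibitem[Ba1]{Ba1} M. Badger, \emph{Generalized rectifiability of measures and the identification problem}, Complex Anal. Synerg. 5 (2019); arXiv:1803.10022.

\bibitem[Ba2]{Ba2} M. Badger, \emph{Rectifiable measures in Ahlfors regular spaces: endpoint constructions}, arXiv:2611.14313.

\bibitem[BS1]{BS1} M. Badger and R. Schul, \emph{Multiscale analysis of 1-rectifiable measures II: characterizations}, Anal. Geom. Metr. Spaces 5 (2017).

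\bibitem[BS2]{BS2} M. Badger and R. Schul, \emph{Square packings and rectifiable doubling measures}, Discrete Anal. 2025:3; arXiv:2309.01283.

\bibitem[BK]{BK} R. Balka and T. Keleti, \emph{Lipschitz images and dimensions}, Adv. Math. 446 (2024); arXiv:2308.02639.

\bibitem[BHH]{BHH} J. Beardwood, J. H. Halton and J. M. Hammersley, \emph{The shortest path through many points}, Proc. Cambridge Philos. Soc. 55 (1959).

\bibitem[BN]{BN} G. Binyamini and D. Novikov, \emph{Complex cellular structures}, Ann. of Math. 190 (2019).

\bibitem[Bi]{Bi} C. G. Bird, \emph{On cost allocation for a spanning tree: a game theoretic approach}, Networks 6 (1976).

\bibitem[BL]{BL} B. Bollob\'as and I. Leader, \emph{Edge-isoperimetric inequalities in the grid}, Combinatorica 11 (1991).

\bibitem[Br]{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991).

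\bibitem[BrL]{BrL} H. Brezis and Y. Li, \emph{Topology and Sobolev spaces}, J. Funct. Anal. 183 (2001).

\bibitem[DS]{DS} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$: au-del\`a des graphes lipschitziens}, Ast\'erisque 193 (1991).

\bibitem[DT]{DT} G. David and T. Toro, \emph{Reifenberg parameterizations for sets with holes}, Mem. Amer. Math. Soc. 215 (2012), no. 1012.

\bibitem[Ga]{Ga} A. G\'asp\'ar, \emph{Solution of Laczkovich's Lipschitz mapping problem}, arXiv:2610.38834.

\bibitem[Ha]{Ha} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996).

\bibitem[HT]{HT} P. Haj\l asz and J. T. Tyson, \emph{Sobolev Peano cubes}, Michigan Math. J. 56 (2008).

\bibitem[Ho]{Ho} J. D. Howroyd, \emph{On dimension and on the existence of sets of finite positive Hausdorff measure}, Proc. London Math. Soc. 70 (1995).

\bibitem[Hy]{Hy} M. Hyde, \emph{A $d$-dimensional Analyst's Travelling Salesman Theorem for general sets in $\R^n$}, preprint (2020).

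\bibitem[Jo]{Jo} P. W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. 102 (1990).

\bibitem[Ok]{Ok} K. Okikiolu, \emph{Characterization of subsets of rectifiable curves in $\R^n$}, J. London Math. Soc. 46 (1992).

\bibitem[Pr]{Pr} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987).

\bibitem[Ro]{Ro} R. T. Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.

\bibitem[So]{So} S. Solecki, \emph{Covering analytic sets by families of closed sets}, J. Symbolic Logic 59 (1994).

\bibitem[Vi]{Vi} M. Villa, \emph{Higher dimensional Jordan curves}, arXiv:1908.10289.

\bibitem[Wo]{Wo} R. Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993).

\end{thebibliography}

\end{document}
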